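\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dist}{dist}

\title{Exact Hopsets for Unweighted Graphs Beat the $\sqrt n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{exact hopset} with hopbound $\beta$ is a set of weighted edges whose addition to a graph changes no distance and lets every finite distance be realized with at most $\beta$ edges. Random sampling gives linear size and $\beta=O(\sqrt n)$, which for weighted graphs is optimal up to logarithmic factors. We prove that it is not optimal for \emph{unweighted} graphs. There is an absolute constant $\delta>0$ such that every unweighted graph, directed or undirected, has an exact hopset with $O(n^{1-\delta})$ edges and hopbound $O(n^{1/2-\delta})$. We also raise the lower bound for linear-size exact hopsets of unweighted graphs from $\Omega(n^{2/7})$ to $\tilde\Omega(n^{1/3})$.
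\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed or undirected graph on $n$ vertices, and let $H$ be a set of new edges in which $(u,v)$ has length $\dist_G(u,v)$. We call $H$ an \emph{exact hopset} with \emph{hopbound} $\beta$ if, whenever $v$ is reachable from $u$, some shortest $u$--$v$ path in $G\cup H$ has at most $\beta$ edges. This is the case $\epsilon=0$ of Cohen's $(\beta,\epsilon)$-hopsets~\cite{Coh00}, which allow stretch $1+\epsilon$.

\paragraph{Background.}
For undirected graphs and fixed $\epsilon>0$, Huang and Pettie~\cite{HP19} and Elkin and Neiman~\cite{EN19} obtained linear size and hopbound $n^{o(1)}$. Huang and Pettie closed their paper by asking whether \emph{exact} hopsets of linear size can have $\beta\ll\sqrt n$. The value $\sqrt n$ comes from the folklore construction, a clique on a random sample of vertices~\cite{UY91,BRR10}.

Kogan and Parter~\cite{KP22} beat sampling when only reachability must be preserved, and Bernstein and Wein~\cite{BW23} matched their bound for stretch $1+\epsilon$ in directed graphs. For exact distances, Bodwin and Hoppenworth~\cite{BH23} showed that sampling is essentially optimal. Their graphs depend on finely tuned weights, which left the question open for unweighted graphs. There the best lower bound is $\Omega(n^{2/7})$, due to Hoppenworth, Xu, and Xu~\cite{HXX25}, and we know of no upper bound better than sampling, even for undirected graphs. See Table~\ref{tab}.

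\renewcommand{\arraystretch}{1.3}
\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Authors}&\textbf{Graphs}&\textbf{Stretch}&\textbf{Hopbound}\\\hline
Kogan and Parter~\cite{KP22}&directed&reachability&$\tilde O(n^{1/3})$\\\hline
Bernstein and Wein~\cite{BW23}&directed, polynomial weights&$1+\epsilon$&$\tilde O(n^{1/3})$\\\hline
Folklore~\cite{UY91,BRR10}&directed, weighted&1&$O(n^{1/2})$\\\hline
Bodwin and Hoppenworth~\cite{BH23}&undirected, weighted&1&$\tilde\Omega(n^{1/2})$\\\hline
Hoppenworth, Xu, and Xu~\cite{HXX25}&undirected, unweighted&1&$\Omega(n^{2/7})$\\\hline\hline
\textbf{New}&(un)directed, unweighted&1&$O(n^{1/2-\delta})$\\\hline
\textbf{New}&undirected, unweighted&1&$\tilde\Omega(n^{1/3})$\\\hline
\end{tabular}
\caption{Hopbounds at (near-)linear size.}\label{tab}
\end{table}

\paragraph{New Results.}
We answer Huang and Pettie's question affirmatively for unweighted graphs. The proof also allows small integer weights.

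\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Every directed or undirected $n$-vertex graph whose edge lengths are integers in $[1,n^\delta]$ has an exact hopset of size $O(n^{1-\delta})$ and hopbound $O(n^{1/2-\delta})$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For infinitely many $n$ there is an undirected unweighted $n$-vertex graph of maximum degree $4$ in which every exact hopset of size $O(n)$ has hopbound $\Omega(n^{1/3}/\log^{10}n)$.
\end{theorem}

Together with~\cite{BH23}, Theorem~\ref{thm:main} separates weighted from unweighted graphs by a polynomial factor. Our $\delta$ is very small, and we make no claim about construction time. The main tool is a density increment theorem for families of shortest paths (Theorem~\ref{thm:inc}).

\begin{remark}
Several ingredients come from earlier work. The greedy framework follows~\cite{BRR10,BBB25}, and Lemma~\ref{lem:zero} is a weak form of Kogan and Parter's chain construction~\cite{KP22}. Sources close to a shortest path are exploited in distance preservers for unweighted graphs~\cite{BV21,HXX25}, and subsystems of path systems are used in~\cite{BHT23}. Lemma~\ref{lem:ball} imitates the derivation of volume bounds from Sobolev inequalities~\cite{Car96}. Lemma~\ref{lem:diamond} uses correlated sampling~\cite{KT02}. The final choice of scale is in the spirit of coarse differentiation~\cite{EFW12}.
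\end{remark}

\section{The Hopset Construction}

We treat an undirected graph as a symmetric digraph and assume $n$ is large. The constant $\delta$ is fixed in Section~\ref{sec:size}. Put $\beta=n^{1/2-\delta}$ and $\ell=\lceil n^{1/2+\delta}\rceil$. A pair of vertices is \emph{close} if some shortest path between them in $G$ has at most $\ell$ edges.

Fix one shortest path for every reachable pair. Random sampling gives a set of $O((n/\ell)\log n)$ vertices that meets every $\ell$ consecutive vertices of these paths. Initially $H$ joins all reachable pairs of this set, using $O(n^{1-2\delta}\log^2n)$ edges.

A close pair is \emph{active} if all its shortest paths in $G\cup H$ have more than $\beta$ vertices. For each active pair choose such a path with the fewest vertices, and let $\Phi\le n^3$ be the sum of the numbers of vertices on these \emph{active paths}. While $\Phi>0$, add to $H$ a nonempty set of edges that maximizes the decrease in $\Phi$ per edge.

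When the process stops the hopbound is at most $2\beta+1$, since every distance is realized by two close pairs and at most one edge between sampled vertices. It remains to bound $|H|$.

\subsection{Lines, Slack, and Density}

Let $d:V\times V\to[0,\infty)$ satisfy $d(v,v)=0$ and the triangle inequality. It need not be symmetric. For the hopset we use $d=\min\{\dist_G,n^2\}$.

A \emph{line} is a nonempty sequence $v_1,\dots,v_h$ of distinct vertices with $d(v_1,v_h)=\sum_i d(v_i,v_{i+1})$. A \emph{system} $F$ is a finite nonempty multiset of lines. An \emph{incidence} is a pair $(v,P)$ with $v$ on the line $P$. A \emph{subsystem} is a system obtained by deleting incidences and cutting lines into consecutive pieces.

A \emph{potential} is a function $\pi:V\to\mathbb R$ for which
\[
d_\pi(u,v)=d(u,v)+\pi(u)-\pi(v)
\]
is always nonnegative. For example, $d(z,\cdot)$ is a potential for every $z$. The function $d_\pi$ satisfies the triangle inequality and is additive along lines. The \emph{$\pi$-length} of a line is $d_\pi(v_1,v_h)$. A system \emph{has slack $R$} if a single potential gives all its lines length at most $R$.

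Suppose $F$ has $I$ incidences, $p$ lines, and $n(F)$ vertices. Its average degree is $N=I/n(F)$ and its average line size is $L=I/p$. Given a constant $c\in(0,1/10]$, its \emph{density} is
\[
\rho(F)=\frac{N^{1+c}L^{2+c}}{n(F)}=\frac{I^{3+2c}}{(n(F)\,p)^{2+c}}.
\]

\begin{theorem}\label{thm:inc}
There are absolute constants $c\in(0,1/10]$ and $s_0\in(0,1/2]$ such that every system $F$ of slack $R>0$ has, for some $s\ge s_0$, a subsystem $F'$ of slack $sR$ with $\rho(F')>2s^c\rho(F)$.
\end{theorem}

Thus $\rho/R^c$ can always be doubled while the slack shrinks by at most a constant factor. The proof is in Section~\ref{sec:inc}.

\subsection{Size Analysis}\label{sec:size}

The active paths form a system. We will use Theorem~\ref{thm:inc} to reach a dense subsystem of slack zero, where preserving distances is only a reachability problem.

\begin{lemma}\label{lem:zero}
Let $F$ be a subsystem of the active paths with slack $0$, with $I$ incidences and average line size $L$. Put $w=n(F)/L\ge1$. If $L\ge80w^{1/3}$, then some set of edges decreases $\Phi$ by $\Omega(I/w^{5/3})$ per edge.
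\end{lemma}

\begin{proof}
Let $\pi$ witness the slack, and write $u\preceq v$ if $d_\pi(u,v)=0$. This is a partial order, and the lines of $F$ are chains. Every increasing sequence from $u$ to $v$ has total $d$-length $d(u,v)$. So the part of an active path between two vertices of a line may be replaced by any such sequence. Unreachable pairs never occur in a replacement, and we omit them below.

Put $h=\lceil w^{1/3}\rceil$ and $g=\lfloor L/40h\rfloor\ge L/80h$. Cut the lines into \emph{segments}, each made of $20h$ blocks of $g$ incidences. At most $I/2$ incidences are left over. Sample each vertex of $F$ into a set $S$ with probability $1/g$. A segment is \emph{good} if $S$ meets at least $5h$ of its $10h$ odd-numbered blocks, which has probability at least $1/2$. Since $\mathrm E|S|\le80wh$, we can fix $S$ so that $|S|\le320wh$ and a quarter of the segments are good.

Remove disjoint $h$-vertex chains from $S$ for as long as possible. This yields $O(w)$ chains. Add all forward edges within each of them. For each $v\in S$ and each removed chain, independently with probability $1/h^2$, add an edge from $v$ to the first vertex $u$ of the chain with $v\preceq u$, if there is one. The expected number of edges is $O(wh^2+w^2/h)=O(w^{5/3})$.

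In a good segment take one sampled vertex from each of $5h$ odd blocks. These form a chain, so fewer than $h$ of them were not removed. Mark $4h$ that were. Each \emph{gap} between consecutive marks has at least $g+1$ edges of the active path. There are two cases.
\begin{itemize}
\item The last $2h$ marks lie on at most $h$ chains. Starting at the first of these marks, repeatedly jump to the last mark on the current chain and then walk to the next mark. At most $h-1$ of the $2h-1$ gaps are walked, so we save at least $hg$ edges.
\item They lie on more than $h$ chains. With probability at least $1/2$, one of the first $h$ marks was joined to one of these chains. Then at most two edges replace at least $h+1$ gaps, again saving $hg$.
\end{itemize}
Segments occupy disjoint portions of the active paths, so the expected decrease in $\Phi$ is $\Omega(I)$. Some outcome attains the ratio of the two expectations.
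\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\alpha=1/\log_2(1/s_0)$ and $\delta=\alpha/14$. Consider one round. For some $N$, the vertices that lie on between $N$ and $2N$ active paths carry $\Omega(\Phi/\log n)$ incidences. Hence $N=\Omega(\Phi/(n\log n))$. These incidences form a subsystem $F_0$ with average line size $\Omega(\beta/\log n)$. The zero potential gives it slack $R_0=2n^{1/2+2\delta}$.

Apply Theorem~\ref{thm:inc} repeatedly until the slack parameter falls below $1$. This happens because $\rho/R^c$ doubles at each step and $\rho$ is bounded on subsystems of $F_0$. It takes $t\ge\alpha\log_2R_0$ steps, so $2^t\ge n^{7\delta}$. The last slack parameter is at least $s_0$, so
\[
\rho(F_t)\ge s_0^c\,2^tR_0^{-c}\rho(F_0)=\Omega\bigl(N^{1+c}n^{7\delta-(2+3c)\delta}/\log^3n\bigr).
\]
Round the last potential down to integers. Since $d$ is integral, the result is a potential under which every line has length $0$ or $1$. Cutting each line at most once gives a subsystem $F^*$ of slack $0$ with $\rho(F^*)\ge N^{1+c}n^{3\delta}$.

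Let $F^*$ have average degree $N^*\le2N$ and average line size $L^*$, and put $w=n(F^*)/L^*$. Then $\rho(F^*)=(N^*L^*)^{1+c}/w$, so $(L^*)^2\ge wn^{3\delta}/4$ and Lemma~\ref{lem:zero} applies. As $F^*$ has $N^*L^*w$ incidences, the decrease in $\Phi$ per edge is
\[
\Omega\bigl(N^*L^*/w^{2/3}\bigr)\ge\Omega\bigl(\rho(F^*)^{1/(1+c)}\bigr)\ge\Omega(Nn^{2\delta})\ge\Phi/U,\qquad U=O(n^{1-2\delta}\log n).
\]
A round that adds $b$ edges therefore multiplies $\Phi$ by at most $1-b/U$. The last round adds at most $U$ edges, and the others add at most $U\ln n^3$ in total. Hence $|H|=O(n^{1-2\delta}\log^2n)$.
\end{proof}

\section{The Density Increment}\label{sec:inc}

We begin with a rough picture. Suppose a system of slack $1$ admits no increment. Then a region that holds a $1/k$ fraction of each line through it has at least a $k^{-2}$ fraction of the vertices, as in the plane. A vertex $z$ of such a region typically gives a potential $d(z,\cdot)$ under which these lines have length about $1/k$. We show that low-slack potentials cannot be too plentiful, which forces the fraction $k^{-2}$ to be tight at every scale. But the length $1/k$ is a total over all distances from $z$, so at some scale much less of it is spent. At that scale low-slack potentials are too plentiful after all.

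We now fix notation. The last vertex of a line $P$ is $t_P$. Put
\[
\chi(u,z,v)=d(u,z)+d(z,v)-d(u,v)\ge0 .
\]
This is unchanged when $d$ is replaced by any $d_\pi$. If $u,v,t$ lie in this order on a line, then
\begin{equation}\label{eq:chi}
\chi(z,v,t)=\chi(u,z,v)-\chi(u,z,t).
\end{equation}
The left side is the length from $v$ to $t$ under the potential $d(z,\cdot)$. Thus $\chi(z,v,t)$ and $\chi(u,z,v)$ are both nonincreasing as $v$ moves forward.

A system $F$ of slack $R\ge s_0$ is \emph{$(\Delta,R)$-stable} if $\rho(F')\le\Delta(s/R)^c\rho(F)$ for every $s\ge s_0$ and every subsystem $F'$ of slack $s$. Note that $\Delta\ge1$. The \emph{mass} $m$, \emph{volume} $x$, and \emph{count} $y$ of $F'$ are its numbers of incidences, vertices, and lines, each divided by the corresponding number for $F$. Sets of incidences and of vertices are measured in the same way. Stability says that
\begin{equation}\label{eq:stable}
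x\ \ge\ T(F'):=\Delta^{-1}(m/x)^{1+c}(m/y)^{2+c}(R/s)^c .
\end{equation}
Exchanging $x$ and $y$ gives an equivalent inequality. All definitions are invariant under reversing $d$ and the lines and negating potentials. The next two subsections hold for any $c\le1/10$ and any $s_0$.

\subsection{Balls and Covers}

\begin{lemma}\label{lem:ball}
Let $F$ be $(\Delta,R)$-stable. Let $F'$ be a subsystem of slack $s\ge s_0$ whose lines have $\pi$-length at most $r$, for some potential $\pi$. Then $F'$ has a vertex $z$ such that its vertices $v$ with $d_\pi(z,v)\le2r$ have volume at least $\epsilon_0T(F')$, where $\epsilon_0=4^{-12}$. The same holds with $d_\pi(v,z)$ in place of $d_\pi(z,v)$.
\end{lemma}

\begin{proof}
By symmetry we prove only the first claim. Keep $s$ fixed and induct on the number $I$ of incidences of $F'$. The case $I=1$ is~\eqref{eq:stable}. Otherwise let $N,L$ be the averages of $F'$ and put $T=T(F')$.

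An incidence is \emph{early} if at least $L/4$ incidences of its line lie at or after it. Keep the early incidences at vertices that have at least $N/4$ early incidences. At least $I/2$ are kept. Cut each line into two pieces of $\pi$-length at most $r/2$ and keep the one with more incidences. Finally, delete incidences until exactly $\lceil I/4\rceil<I$ remain. The result $F_1$ has $T(F_1)\ge4^{-4}T$. By induction there are a vertex $z$ and a set $B$ of vertices of $F_1$, all within distance $r$ from $z$, with volume $b_1\ge\epsilon_04^{-4}T$.

From each line of $F'$ that has an early incidence in $B$, take the suffix starting at the first one. These suffixes form a subsystem within distance $2r$ from $z$. If its volume is $b\ge b_1$, then its average degree is at least $(b_1/b)N/4$, and its lines have size at least $L/4$. By~\eqref{eq:stable}, $b\ge4^{-4}(b_1/b)^2T$. Hence $b^3\ge4^{-12}\epsilon_0^2T^3=(\epsilon_0T)^3$.
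\end{proof}

An \emph{$s$-class} of $F$ is a set of incidences together with a potential $\pi$ such that $d_\pi(v,t_P)\le s$ for each member $(v,P)$. We view it as a subsystem of slack $s$, without cutting lines. A family of $s$-classes is a \emph{$(\mu,\lambda,s)$-cover} if, for some $M>0$, each line meets at most $M$ classes, the masses sum to at least $\mu M$, and the volumes sum to at most $M/\lambda$. Necessarily $\mu\le1$.

\begin{lemma}\label{lem:cover}
If a $(\Delta,R)$-stable system has a $(\mu,\lambda,s)$-cover with $s\ge s_0$, then $(\lambda R/s)^c\le C\Delta\mu^{-4}$, where $C$ depends only on $c$.
\end{lemma}

\begin{proof}
Put $Q=\epsilon_0\Delta^{-1}(\mu/4)^4(\lambda R/s)^c$. A \emph{witness} for $(v,P)$ is a vertex $u$ of $F$ with $\chi(u,v,t_P)\le3s$. An incidence is \emph{rich} if its witnesses have volume at least $Q\lambda$.

We claim that the rich incidences have mass at least $\mu/2$. If not, delete them from all classes. The masses still sum to more than $\mu M/2$, while the quantities $\lambda x+y$ sum to at most $2M$. So some class has $m>(\mu/4)(\lambda x+y)$. Let $\pi$ be its potential. By Lemma~\ref{lem:ball} it has an incidence $(v,P)$ for which the vertices $u$ with $d_\pi(u,v)\le2s$ have volume at least $Q\lambda$. Each of them satisfies $\chi(u,v,t_P)\le d_\pi(u,v)+d_\pi(v,t_P)\le3s$. So $(v,P)$ is rich, a contradiction.

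In particular $Q\lambda\le1$. Let each line with a rich incidence choose $M'=\lceil Q\lambda\,n(F)\rceil$ witnesses for its first one. They are also witnesses for its later incidences. For each vertex $u$, the rich incidences on lines that chose $u$ form a $3s$-class with potential $d(u,\cdot)$. The volumes sum to at most $n(F)\le M'/(Q\lambda)$, so we have a $(\mu/2,Q\lambda,3s)$-cover.

For the new cover, $Q$ becomes $Q\,(Q/3)^c/16$. If $Q\ge3\cdot16^{1/c}$, then repeating this step never decreases $Q$ and makes $\lambda$ arbitrarily large, contrary to $Q\lambda\le1$. Hence $Q<3\cdot16^{1/c}$.
\end{proof}

\subsection{Diamonds}

A nonempty vertex set $D$ is a \emph{$\pi$-diamond} of radius $r$ with \emph{hub} $z_D$ if there is a vertex $z^-$ such that $d_\pi(z^-,u)\le r$ and $d_\pi(u,z_D)\le r$ for all $u\in D$. The next lemma shows that, for a suitable potential, a detour through the hub is expensive only toward a small set of destinations.

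\begin{lemma}\label{lem:shadow}
Suppose the lines of $F$ have $\pi$-length at most $R$. There is a potential $\pi^*$, with $d_{\pi^*}\ge d_\pi/2$, under which they have length at most $2R$ and the following holds. Let $D$ be a $\pi^*$-diamond of radius $r$ and let $0<\theta\le R$. Consider the vertices $v$ that lie at or after some $u\in D$ on a line of $F$ and satisfy $\chi(u,z_D,v)\ge\theta$. They have volume at most $8r/\theta$.
\end{lemma}

\begin{proof}
Put $f_v(u)=\min\{d_\pi(u,v),2R\}$ and let $g$ be the average of $f_v$ over the vertices $v$ of $F$. We have $f_v(u)-f_v(u')\le d_\pi(u,u')$, and likewise for $g$. Take $\pi^*=\pi-g/2$. Then
$d_{\pi^*}(u,u')=d_\pi(u,u')+(g(u')-g(u))/2$, which gives the first two claims.

The set $D$ is a $\pi$-diamond of radius $2r$, so $\phi(v)=4r+f_v(z_D)-f_v(z^-)$ is nonnegative. Its average is $4r+g(z_D)-g(z^-)\le4r+2d_{\pi^*}(z^-,z_D)\le8r$. For $u,v$ as in the statement,
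\[
f_v(z_D)\ge\theta+d_\pi(u,v)-2r\qquad\text{and}\qquad f_v(z^-)\le2r+d_\pi(u,v).
\]
The first bound survives the truncation because its right side is at most $2R$. So $\phi(v)\ge\theta$, and Markov's inequality finishes the proof.
\end{proof}

A \emph{$k$-decomposition} of $F$ is a subsystem of count at most $k$, with a partition of its vertices into \emph{parts}, such that each of its lines lies in one part. We call its lines \emph{pieces} and its incidences \emph{retained}.

\begin{lemma}\label{lem:diamond}
There is an absolute constant $A\ge1$, independent of $c$, with the following property. Let $F$ be $(\Delta,R)$-stable, with lines of $\pi$-length at most $R$. Let $0<\gamma\le1/2$ and $K\ge(\Delta/\gamma)^A$. Then $F$ has a $K$-decomposition of mass at least $1-\gamma$ whose parts are $\pi$-diamonds of radius $1000R(\ln K)/K\le R$. Moreover, $\chi(u,z_D,t_P)<R$ whenever $P$ is a line of $F$, the incidence $(u,P)$ is retained, and $u$ is in part $D$.
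\end{lemma}

\begin{proof}
Since $\Delta/\gamma\ge2$, taking $A$ large makes $K$ larger than any fixed polynomial in $\Delta/\gamma$. Take $\pi^*$ from Lemma~\ref{lem:shadow} and put $b=100R/K$. Let $f_v(z)=\exp(-d_{\pi^*}(z,v)/b)$, and let $Z(v)\le1$ be the average of $f_v(z)$ over the vertices $z$ of $F$.

\emph{The partition.} The incidences with $Z(v)<K^{-4}$ have mass at most $\gamma/8$. Otherwise, cut them into at most $K$ pieces per line, each of $\pi^*$-length at most $b$. Lemma~\ref{lem:ball} with $s=R$ finds among them a vertex with $Z(v)\ge e^{-2}\epsilon_0\Delta^{-1}(\gamma/8)^4K^{-3}\ge K^{-4}$, a contradiction. Delete these incidences, and do the same with the direction reversed.

Draw independent pairs $(z_i,\xi_i)$, $i\ge1$, with $z_i$ a uniform vertex of $F$ and $\xi_i$ uniform in $[0,1]$. Label $v$ with the first $z_i$ for which $\xi_i\le f_v(z_i)$. Let $u,v$ be consecutive remaining vertices of a line, and put $\tau=d_{\pi^*}(u,v)/b$. Then $f_v\ge e^{-\tau}f_u$, so their labels agree with probability at least
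\[
\frac{\sum_z\min\{f_u(z),f_v(z)\}}{\sum_z\max\{f_u(z),f_v(z)\}}\ge e^{-2\tau}\frac{Z(u)}{Z(v)}.
\]
They differ with probability at most $2\tau+\ln(Z(v)/Z(u))$. Summing along the line, the expected number of label changes is at most $K/25+4\ln K$. The label $z$ of a remaining vertex $v$ has $d_{\pi^*}(z,v)>r:=5b\ln K$ with probability at most $K^{-5}/Z(v)\le1/K$. In that event we delete $v$.

Assign second labels in the same way with the direction reversed, and group vertices by their pair of labels. The groups are $\pi^*$-diamonds of radius $r$, hence $\pi$-diamonds of radius $2r$. Cutting at label changes gives expected count at most $K/4$. By Markov's inequality, some outcome has count at most $K$ and total deleted mass at most $\gamma/4+8/K\le\gamma/2$.

\emph{The hubs.} It suffices to show that the remaining incidences with $\chi(u,z_D,t_P)\ge R$ have mass at most $\gamma/2$. Suppose not, and let $L$ be the average line size of $F$. Call such an incidence \emph{bad} if at least $\gamma L/4$ incidences of $P$ lie at or after it. The bad incidences have mass more than $\gamma/4$. Those in one diamond form a subsystem, without cutting lines. Over all diamonds the volumes sum to at most $1$ and the counts to at most $K$. So for some $D$ this subsystem has $m>(\gamma/8)(x+y/K)$. By~\eqref{eq:stable} with $x,y$ exchanged,
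\[
y\ge\Delta^{-1}(\gamma/8)^4K^{-(1+c)}.
\]
Take the suffix of each line of $F$ from its first bad incidence in $D$. These suffixes have count $y$ and mass at least $\gamma y/4$. By~\eqref{eq:chi} and Lemma~\ref{lem:shadow}, their volume is at most $8r/R$. Stability gives $(\gamma/4)^4y^{1+c}\le\Delta(8r/R)^2$. As $(1+c)^2\le1.21$, the two inequalities yield $K^{0.79}/\ln^2K=O(\Delta^3\gamma^{-12})$. This is false for large $A$.
\end{proof}

\subsection{Stable Systems Are Two-Dimensional}

Fix $c=1/(30A)$. Suppose that $F$ violates Theorem~\ref{thm:inc}. After scaling $d$, it is $(2,1)$-stable. Let $L$ be its average line size. Let $\pi$ be the potential \emph{produced} by Lemma~\ref{lem:shadow} for $F$, so that lines have $\pi$-length at most $2$. From now on, \emph{positions} are counted along the lines of $F$, and sizes are relative to $F$ unless stated otherwise.

The incidences at a vertex of maximum degree form a subsystem of slack $s_0$. Stability then gives $1\le2s_0^cL^{2+c}/n(F)\le2s_0^cn(F)^2$. So, given any $k^*$, we may take $s_0$ small enough that $s_0\le1/k^*$ and $n(F)\ge(k^*)^2$. We choose $k^*$ at the end. Three observations will each be used twice. In them, $1\le k\le k^*$ and $s\ge s_0$.

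\begin{enumerate}
\item[(O1)] The pieces of a $k$-decomposition can be cut into \emph{short} pieces of total count at most $4k$. A short piece has $\pi$-length at most $1/k$, and its ends are at most $L/k$ positions apart. Indeed, a line $P$ needs at most $2k+|P|k/L$ extra cuts.
\item[(O2)] A subsystem of slack $1/k$ with $x\le X/k^2$ and $m\ge\xi(x+y/k)$, where $\xi\le1$, is $(2X\xi^{-4},1/k)$-stable. Indeed, its density is at least $\xi^4X^{-1}k^{-c}\rho(F)$.
\item[(O3)] Suppose vertex-disjoint subsystems, each of slack $s$ and volume at most $\omega$, have total mass $m$ and total count at most $y$. Then $m^4\le32\,\omega\,y^{2+c}s^c$. Indeed, one of them has $m'\ge(m/2)(x'+y'/y)$, and we apply~\eqref{eq:stable} to it.
\end{enumerate}

\begin{lemma}\label{lem:structure}
There is a constant $\gamma_0\in(0,1/100]$, independent of $k^*$ and $s_0$, with the following property. Let $0<\gamma\le\gamma_0$, $X=\gamma^{-450A}$, and $X\le k\le k^*$. Then $F$ has a $k$-decomposition of mass at least $1-\gamma$ whose parts $D$ have volume at most $X/k^2$ and have hubs $z_D$ such that, for some $\sigma\le X^{5A}/k$:
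\begin{enumerate}
\item[(a)] if $(u,P)$ is retained, $u\in D$, and $v$ is at least $\sigma L$ positions after $u$ on $P$, then $\chi(u,z_D,v)\le\sigma$;
\item[(b)] the retained incidences of one line of $F$ in one part span $\pi$-length at most $3\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We induct on $\lfloor\log_2k\rfloor$, for all $\gamma$ at once. Put
\[
k_0=\max\{\gamma^{-2},\,k/X^{5A}\},\qquad \sigma=1/k_0,\qquad K=k/(4k_0)\le X^{5A}.
\]

\emph{A coarser decomposition.} There is a $k_0$-decomposition of mass at least $1-\gamma/2$ with parts of volume at most $X_0/k_0^2$, where $X_0$ is as follows. If $k_0=\gamma^{-2}$, use a single part and $X_0=\gamma^{-4}$. Otherwise take $X_0=X^4$. In that case we use the induction hypothesis with $\gamma/2$ when $k_0\ge(\gamma/2)^{-450A}$, and a single part when $k_0$ is smaller. In all cases $K\ge(X_0\gamma^{-6})^A$.

Make the pieces short by (O1). Discard the parts whose subsystems have $m<(\gamma/40)(x+y/k_0)$, losing mass at most $\gamma/8$. By (O2), each remaining part carries a $(\Delta,\sigma)$-stable system with $8\Delta/\gamma\le X_0\gamma^{-6}$, provided $\gamma_0$ is small.

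\emph{Refinement.} Apply Lemma~\ref{lem:diamond} to each of these systems, with parameters $\pi$, $\gamma/8$, and $K$. We obtain a $k$-decomposition of $F$ of mass at least $1-3\gamma/4$. Its parts are $\pi$-diamonds of radius $r=4000(\ln K)/k\le\sigma$. A retained incidence at $u\in D$ satisfies $\chi(u,z_D,t)<\sigma$, where $t$ is the end of its short piece. This gives (a) by~\eqref{eq:chi}. It also gives $d_\pi(z_D,t)\le2\sigma$. So if $u'\in D$ precedes $u$ on the same line, then $d_\pi(u',u)\le d_\pi(u',t)\le r+2\sigma$, which is (b).

\emph{Large parts.} It remains to show that the parts of volume more than $X/k^2$ hold mass at most $\gamma/4$, since we can then discard them. Suppose they hold more. Using $n(F)\ge k^2$, split them into \emph{cells} of volume between $X/k^2$ and $4X/k^2$. There are at most $k^2/X$ cells, and each is a diamond with the hub of its part.

Put $M=\lceil kX^{-2/3}\rceil\le2kX^{-2/3}$. Each line \emph{selects} the first $M$ distinct cells visited by its retained incidences, or all of them if there are fewer. By (b) and (O3), the retained incidences lying in a cell selected by their line have mass $m$ with
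\[
m^4\le128\,Xk^{-2}M^{2+c}(3\sigma)^c=O(X^{-1/3+5Ac})=O(X^{-1/6}).
\]
So $m\le\gamma/16$. Every other retained incidence in a cell comes after its line's first visits to $M$ selected cells. Call it \emph{late} if it is at least $\sigma L$ positions after all these first visits. This condition excludes mass at most $\sigma\le\gamma/16$, so the late incidences have mass at least $\gamma/8$.

Consider a late incidence $(v,P)$ and a cell $D$ selected by $P$, first visited at $u$. Assign to this pair the least $s\in\{r,2r,4r,\dots\}$ with $\chi(u,z_D,v)\le s$. By (a), at most $\log_2K$ values occur. Fix the most frequent value $s$, and for each cell $D$ collect the incidences paired with it at that value. By~\eqref{eq:chi} they form an $s$-class with potential $d(z_D,\cdot)$. Its volume is at most $16r/s$. This is trivial if $s=r$, and otherwise follows from Lemma~\ref{lem:shadow} with $\theta=s/2$. We have built a $(\mu,\lambda,s)$-cover of $F$ with
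\[
\mu=\frac{\gamma}{8\log_2K},\qquad \frac\lambda s=\frac{MX}{16rk^2}\ge\frac{X^{1/3}}{64000\ln K}.
\]
Now $X^{c/3}=\gamma^{-5}$ and $\log K=O(\log(1/\gamma))$. So Lemma~\ref{lem:cover} gives $\gamma^{-5}=O(\gamma^{-4}\log^5(1/\gamma))$, which is false for small $\gamma_0$.
\end{proof}

\subsection{Choosing a Scale}

\begin{proof}[Proof of Theorem~\ref{thm:inc}]
Let $F$ be as above. Fix $\gamma=\gamma_0$ and the corresponding constant $X$. We will choose a small constant $\eta$ depending on $X$, and then a large integer $q$. Put
\[
k_j=400^jX\quad(1\le j\le q+1),\qquad k=k^*=X^{5A}k_{q+1}/\eta,\qquad \sigma=X^{5A}/k,\qquad s=100\sigma/q .
\]
Finally, take $s_0\le s$ small enough for $k^*$. Implicit constants below do not depend on $q$ or $s_0$.

Take the $k$-decomposition of Lemma~\ref{lem:structure} and call it \emph{fine}. Properties (a) and (b) hold with the present $\sigma$. For a retained incidence $(u,P)$ with $u\in D$, its \emph{$j$th drop} is the total decrease of $\chi(u,z_D,v)$ as $v$ ranges over the vertices of $P$ between $L/k_{j+1}$ and $L/k_j$ positions after $u$. It is zero if there are none. Since $\sigma\le1/k_{q+1}$, property (a) and monotonicity show that the $q$ drops sum to at most $\sigma$. So for some $j\le q$, the incidences whose $j$th drop exceeds $s$ have mass at most $0.01$. Fix this $j$ and write $k'=k_j$.

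Take also the $k'$-decomposition of Lemma~\ref{lem:structure}, call it \emph{coarse}, and make its pieces short. Keep the incidences that are retained in both decompositions and have $j$th drop at most $s$. Their mass is at least $0.97$.

An \emph{atom} is the intersection of a fine part and a coarse part. The kept incidences in an atom, grouped by short piece, form a subsystem of slack $3\sigma=O(1/k)$ by (b). The counts of these subsystems sum to at most $k+4k'\le2k$. By (O3), the atoms of volume at most $\eta/k^2$ hold mass at most $0.01$ if $\eta$ is small. Discard them.

Let each short piece select the first $M=\lfloor\eta k/k'\rfloor\ge1$ distinct atoms visited by its remaining incidences, or all of them if there are fewer. Apply (O3) with $\omega=X/k^2$ and $y=4\eta k$. For small $\eta$, the incidences lying in an atom selected by their piece have mass at most $0.01$. Call any other remaining incidence \emph{late} if it is at least $L/k_{j+1}$ positions after its piece's first visits to all $M$ selected atoms. This condition excludes mass at most $4k'/k_{j+1}=0.01$.

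The late incidences, grouped by short piece, have mass at least $0.9$ and count at most $4k'$. So in some coarse part $W$ they form a subsystem $F_W$ with $m\ge(x+y/k')/10$. By (O2), $F_W$ is $(O(1),1/k')$-stable.

For each surviving atom in $W$, form the class of all incidences of $F_W$ whose piece selected it. Give this class the potential $d(z_D,\cdot)$, where $D$ is the atom's fine part. Let $v$ be a member, let $t$ be the end of its line in $F_W$, and let $u$ be its piece's first visit to the atom. Both $v$ and $t$ are between $L/k_{j+1}$ and $L/k_j$ positions after $u$. By~\eqref{eq:chi}, $\chi(z_D,v,t)$ is at most the $j$th drop at $u$, which is at most $s$. So these are $s$-classes of $F_W$.

Each line of $F_W$ is contained in exactly $M$ classes and meets no others. The number of classes is at most $(X/k'^2)/(\eta/k^2)=O(M^2)$, and each has volume at most $1$ relative to $F_W$. They therefore form a $(1,\lambda,s)$-cover of $F_W$ with $\lambda=\Omega(1/M)=\Omega(k'/k)$. With $R=1/k'$ we get
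\[
\frac{\lambda R}{s}=\Omega\left(\frac{q}{k\sigma}\right)=\Omega(q).
\]
For a large enough constant $q$, this contradicts Lemma~\ref{lem:cover}.
\end{proof}

\section{The Lower Bound}

As in~\cite{BH23,VXX24}, we use a layered graph in which each layer tests a direction against a threshold. Our thresholds are Farey fractions, and those with large denominators, which need long edges, are used rarely.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
A \emph{step of order $j$} is a triple of integers $(i,a,b)$ with $i\in\{1,2\}$ and $1\le a\le b\le2^j$. Let $B_0$ list the two steps of order $0$. Let $B_j$ consist of eight copies of $B_{j-1}$ followed by all steps of order $j$. Fix $J$ and put $L=8^J$. The values $b$ in $B_J$ sum to at most $w=2(J+1)L$.

The layers are copies of $\{1,\dots,2w\}^2$, and consecutive layers are linked according to the steps of $B_J$. At step $(i,a,b)$, join each $u$ to $u$ in the next layer by a path of $b$ edges. Also join it to $u+be_i$, when that vertex exists, by a path of $b+a$ edges. The graph has $n=O(w^3)$ vertices and maximum degree $4$.

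For $u\in\{1,\dots,w\}^2$ and $\lambda\in(0,1)^2$ with irrational coordinates, let $P(u,\lambda)$ start at $u$ in the first layer and take the second option exactly when $a<\lambda_ib$. Give a vertex $v$ of layer $t$ the value $\lambda\cdot v+\psi_t$, where $\psi_{t+1}-\psi_t=b+\min\{0,a-\lambda_ib\}$. Each option, traversed forward, raises this value by a positive amount that is at most its length. Equality holds only for the chosen option. Hence $P(u,\lambda)$ is the unique shortest path between its ends, and it can only use hopset edges that join two of its own vertices.

The fractions with denominator at most $2^j$ cut $[0,1]$ into \emph{$j$-intervals}. If the ends of such an interval have reduced denominators $b\le b'$, then $b+b'>2^j$ and its length is $1/(bb')\le2^{1-j}/b$. At most $2b$ intervals have a given $b$. So those longer than $T4^{-j}$ have total length at most $8/T$. Put $T=32(J+1)$, and call $\lambda$ \emph{generic} if neither coordinate lies in such a long interval for any $j\le J$. A uniform $\lambda$ is generic with probability at least $1/2$.

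Call the last layers of the $L$ copies of $B_0$ \emph{checkpoints}. A hopset edge that advances past between $3\cdot8^j$ and $24\cdot8^j$ checkpoints spans a full copy of $B_j$. If $P(u,\lambda)$ can use this edge, then by uniqueness the edge determines the $j$-intervals of $\lambda_1$ and $\lambda_2$. Given $\lambda$, it also determines $u$. So for uniform $(u,\lambda)$, the probability that $\lambda$ is generic and the edge is usable is at most $T^216^{-j}w^{-2}$.

Let $|H|=O(w^3)$, and count only generic outcomes. The usable edges with $j\ge j_0$ then pass $O(wT^22^{-j_0})$ checkpoints in expectation. This is below $L/4$ for a suitable $2^{j_0}=O(J^3)$. On some generic path they therefore pass at most $L/2$ checkpoints. Every other edge passes at most $3\cdot8^{j_0}=O(J^9)$, so the hopbound is $\Omega(L/J^9)=\Omega(n^{1/3}/\log^{10}n)$.
\end{proof}

\section{Conclusion}

The optimal hopbound of linear-size exact hopsets has exponent $1/2$ in weighted graphs. In unweighted graphs we have placed the exponent between $1/3$ and a constant strictly below $1/2$.

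Our gain is small because each increment only doubles $\rho/R^c$, while the slack may shrink by a very large constant. Is the true exponent $1/3$? Sampling can be beaten for integer weights up to $n^\delta$; how large must the weights be before it becomes optimal? Finally, can the hopsets of Theorem~\ref{thm:main} be built in near-linear time?

\end{document}
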